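\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\An}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{\bfseries The critical point of random quantum Potts\\
and Heisenberg chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the phase transition of the random-cluster model on
$\Z\times\R$, for every $q\geq1$, when the couplings are independent in
space and constant in time. For self-dual families of laws whose support
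is a compact interval, the transition occurs at the self-dual point, and
spatial correlations decay exponentially below it. This determines the
critical point of the random transverse-field Potts chain. It also shows
that any nonzero dimerization of the random antiferromagnetic Heisenberg
chain produces exponential decay. The disorder need not be weak or
strong, and no exact solution is used.
\end{abstract}

\section*{Introduction}

The ground state of a quantum spin chain with random couplings can be
viewed as a planar system whose disorder is constant along one axis.
Systems of this kind have been studied since the work of McCoy and Wu in
1968~\cite{MW}. They differ sharply from homogeneous ones. Rare stretches
of the chain that lie in the wrong phase cause singularities on both
sides of the transition, and at criticality a distance $n$ is expected to
correspond to a time whose logarithm is of order $\sqrt n$
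\cite{Fisher94,Fisher95}.

Several such chains share a graphical representation. Fix $q\geq1$ and a
probability measure $\mu$ \emph{whose support is a compact interval of
$(0,\infty)$}. Let $(\lambda_j)_{j\in\Z}$ be independent with law $\mu$,
and for $\delta\in\R$ set
\[
  J_x=q\lambda_{2x+1}\e^{\delta},\qquad h_x=\lambda_{2x}\e^{-\delta}.
\]
Cut each line $\{x\}\times\R$ at rate $h_x$, join it to the next line by
bridges at rate $J_x$, and weight the result by
$q^{\#\text{clusters}}$. This defines the \emph{random-cluster model on
$\Z\times\R$ in the environment $\lambda$}.

Planar duality exchanges cuts and bridges. It does not preserve the model
in a given environment, but in law it replaces $\delta$ by $-\delta$. If
there is a single transition, it must therefore occur at $\delta=0$. This
is the prediction of Senthil and Majumdar for Potts chains~\cite{SM}, and
of Hyman, Yang, Bhatt and Girvin for the Heisenberg chain~\cite{HYBG}.
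The difficulty is to exclude an intermediate phase.

\bigskip

Our first result confirms the prediction.

\begin{theorem}\label{thm:critical}
Let $q\geq1$ and $\delta\neq0$. For almost every environment, the free
and wired infinite-volume measures coincide. Under this measure $\phi$,
there is almost surely an unbounded cluster if $\delta>0$, and almost
surely none if $\delta<0$.
\end{theorem}

To our knowledge, the critical point was known in two situations. For
$q=2$, the chain reduces to free fermions, and the transition can be
located for general couplings~\cite{MW,Pfeuty}. Without disorder,
Duminil-Copin, Li and Manolescu treated all $q\geq1$~\cite{DLM}. For
random couplings and general $q$, comparison with percolation and
multiscale analysis give information far from the
transition~\cite{AKN,CKP,Klein}. When the disorder is instead independent
in both directions, Chayes and Shtengel showed that the self-dual point
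has critical features, leaving open the possibility of a critical phase
around it~\cite{CS}.

We also prove that the transition is sharp in space.

\begin{theorem}\label{thm:decay}
Let $q\geq1$ and $\delta<0$. There exists $c=c(q,\mu,\delta)>0$ such
that, for almost every environment and all sufficiently large $|x|$,
\[
  \phi\big((0,0)\leftrightarrow(x,0)\big)\leq\e^{-c|x|}.
\]
\end{theorem}

Exponential decay in time is not to be expected, because of the rare
ordered stretches. Methods that produce decay in all directions, such as
that of~\cite{DRT}, thus do not apply directly.

\bigskip

The strategy comes from the determination of the critical point on
$\Z^2$ by Beffara and Duminil-Copin~\cite{BDC}. Self-duality under
periodic boundary conditions gives a crossing estimate. A sharp threshold
theorem, made available by translation symmetry, turns it into crossings
of high probability. An inequality for Hamming distances then gives
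decay.

Two steps need new arguments. The first is the passage to long
rectangles. The reflection argument of~\cite{BDC} uses symmetries that
our measures lack, and we do not know which rectangles play the role of
squares. We use instead the fact that a small dilation of time can be
compensated by a small increase of $\delta$. Two sharp thresholds, one in
time for a fixed environment and one in space for the averaged measure,
amplify this gain into a polynomial gain in both directions. The second
step is exponential decay. The cluster size need not have finite moments,
so we prove directly, by an induction on scales, that minimal cuts grow
linearly.

The underlying tools are borrowed. We use the influence inequality
of~\cite{BKKKL,FK}, its transfer to monotonic measures by Graham and
Grimmett~\cite{GG}, the inequality of Grimmett and Piza~\cite{GP}, and a
version of the sprinkling lemma of~\cite{ACCFR}. The use of symmetric
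sharp thresholds for crossings follows Bollob\'as and Riordan~\cite{BR}.

\bigskip

For integer $q$, the theorems describe the ground state of the Potts
chain. Let $M_x$ act at site $x$ as the $q\times q$ matrix whose entries
all equal $1$.

\begin{theorem}\label{thm:potts}
Let $q\geq2$ be an integer and let $\langle\cdot\rangle_n$ be the ground
state of
\[
  -\sum_{x=-n}^{n-1}J_x\one_{\{\sigma_x=\sigma_{x+1}\}}
  -\sum_{x=-n}^{n}h_xM_x .
\]
Set $\Gamma(x)=\lim_n\langle\one_{\{\sigma_0=\sigma_x\}}\rangle_n-1/q$.
If $\delta<0$, then $\Gamma(x)$ decays exponentially for almost every
environment. If $\delta>0$, its average over the environment is bounded
away from $0$ uniformly in $x$.
\end{theorem}

The case $q=4$ also describes the spin-$\frac12$ antiferromagnet.

\begin{theorem}\label{thm:heisenberg}
Let $\langle\cdot\rangle_n$ be the ground state of
\[
  \sum_{j=-2n}^{2n}\lambda_j\,\e^{(-1)^{j+1}\delta}\;
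  \mathbf S_j\cdot\mathbf S_{j+1}.
\]
For every $\delta\neq0$ there exists $c>0$ such that, for almost every
environment and all sufficiently large $|j|$, we have
$\limsup_n|\langle\mathbf S_0\cdot\mathbf S_j\rangle_n|\leq\e^{-c|j|}$.
\end{theorem}

\bigskip

Several questions remain. We prove nothing about the exponents predicted
at $\delta=0$. Our hypothesis on $\mu$ excludes two-valued laws and
couplings arbitrarily close to $0$. Self-duality is used at every scale,
so sharpness for two unrelated laws of $J$ and $h$ is not covered.
Finally, the dilation argument is specific to continuous time.

\bigskip

Section~\ref{sec:basic} collects standard properties of the model.
Section~\ref{sec:crossings} contains the crossing estimates at the
self-dual point, and Section~\ref{sec:threshold} the differential
inequalities. Theorems~\ref{thm:critical} and~\ref{thm:decay} are proved
in Section~\ref{sec:proofs}. Section~\ref{sec:chains} deals with the two
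spin chains.

\section{Basic properties of the model}\label{sec:basic}

General references are~\cite{Grimmett} for finite graphs
and~\cite{AKN,AN,Bjornberg} for continuous time.

\paragraph{Configurations and measures.}
A \emph{configuration} $\omega$ consists of a locally finite set of
\emph{cuts} in $\Z\times\R$ and a locally finite set of \emph{bridges} in
$(\Z+\frac12)\times\R$. A \emph{path} moves along the lines
$\{x\}\times\R$ without passing a cut, and may jump between $(x,t)$ and
$(x+1,t)$ if there is a bridge at $(x+\frac12,t)$. Space is horizontal
and time is vertical.

Let $\theta\in\R^\Z$ be bounded and let $\Lambda$ be a box. Take
independent Poisson processes in $\Lambda$, with cuts at $x$ of intensity
$\e^{-\theta_{2x}}$ and bridges at $x+\frac12$ of intensity
$q\e^{\theta_{2x+1}}$. Weighting by $q^{\#\text{clusters}}$ and
normalizing gives the \emph{free} measure $\phi^0_{\theta,\Lambda}$. For
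the \emph{wired} measure $\phi^1_{\theta,\Lambda}$, the clusters touching
$\partial\Lambda$ are counted as one. The model of the introduction has
parameter $\theta+\delta$, where
\[
  \theta_j=(-1)^{j+1}\log\lambda_j .
\]
We write $\PP$ and $\E$ for probability and expectation with respect to
this random $\theta$. We always take $\delta$ in a fixed bounded
interval, so that all intensities are bounded away from $0$ and $\infty$.

\paragraph{Lattice approximation and monotonicity.}
Allow cuts only at times in $(\Z+\frac13)/m$ and bridges only at times in
$(\Z+\frac23)/m$, each with probability equal to its intensity divided by
$m$. After weighting, this is a random-cluster model on a finite graph,
whose open edges are the bridges present and the cuts absent. It
converges to the continuous model as $m\to\infty$.

A function is \emph{increasing} if it does not decrease when a bridge is
added or a cut is removed. The measures satisfy the FKG inequality, and
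they increase stochastically with $\theta$ and with the boundary
condition. The infinite-volume limits $\phi^0_\theta$ and $\phi^1_\theta$
exist and are invariant under translations in time. Since the $\theta_j$
are independent, increasing functions of $\theta$ are positively
correlated under $\PP$. We call this last fact the Harris inequality.

\paragraph{Cells and finite energy.}
For $b=(x,k)\in\Z^2$, the \emph{cell} $b$ is
$\{x,x+\frac12\}\times[k,k+1]$. It is contained in both regions
\[
  R_b^+=\{x,x+\tfrac12,x+1\}\times[k,k+1],\qquad
  R_b^-=\{x-\tfrac12,x,x+\tfrac12\}\times[k,k+1].
\]
Let $G_b^+$ be the increasing event that $R_b^+$ contains no cut and at
least one bridge. Let $G_b^-$ be the decreasing event that $R_b^-$
contains no bridge and at least one cut. Their probabilities are bounded
below, uniformly in the configuration outside the region.

On $G_b^+$ the two segments in $R_b^+$ belong to one cluster, and on
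$G_b^-$ no path goes through $R_b^-$. Hence, for each sign, all
configurations of $R_b^\pm$ that belong to $G_b^\pm$ induce the same law
outside $R_b^\pm$. They also have the same effect on crossings of
rectangles with integer corners.

To \emph{close} the cell $b$ means to delete the bridges in $R_b^-$ and
to add a cut at $(x,k+\frac12)$. The resulting configuration is denoted
by $\omega^b$.

\paragraph{Planar duality.}
The dual configuration lives on $(\Z+\frac12)\times\R$. Its cuts are the
bridges of $\omega$ and its bridges are the cuts of $\omega$. By Euler's
formula, the dual of $\phi^0_\theta$, shifted by $-\frac12$, is
$\phi^1_{\theta^\star}$, where $\theta^\star_j=-\theta_{j+1}$. Note that
$(\theta+\delta)^\star=\theta^\star-\delta$, and that $\theta^\star$ has
the same law as $\theta$.

\paragraph{Periodic boundary conditions.}
Let $\phi^K_\theta$ be the measure on the cylinder $(\Z/K\Z)\times\R$,
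which depends on $2K$ parameters. A slab of height $1$ in which every
cell satisfies $G_b^+$ decouples the past from the future, and has
conditional probability at least $c^K$. The limit of infinite height is
therefore unique and mixes exponentially in time. Its dual is exactly
$\phi^K_{\theta^\star}$. We set
\[
  \An_\delta(A)=\E\big[\phi^K_{\theta+\delta}(A)\big].
\]
This averaged measure is invariant under translations in space and time,
and $\An_0$ is self-dual. \emph{No constant below depends on $K$.}

\paragraph{Derivatives and uniqueness for almost every $\delta$.}
Let $N$ be the number of bridges minus the number of cuts. For a bounded
local function $f$,
\begin{equation}\label{eq:russo}
  \frac{d}{d\delta}\phi_{\theta+\delta}[f]=\Cov(N,f).
\end{equation}
This holds in a box, and also on the cylinder, where the covariance is a
convergent sum over cells.

Let $Z^0$ and $Z^1$ be the partition functions in $\Lambda=[-n,n]^2$. The
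mean number of clusters touching $\partial\Lambda$ is $O(n)$, so Jensen's
inequality gives $0\leq\log(Z^0/Z^1)\leq Cn$. The derivative of
$\log(Z^1/Z^0)$ in $\delta$ is the difference between the wired and free
means of $N$ in $\Lambda$. It is at least the same difference for the
infinite-volume measures. Integrate in $\delta$, apply $\E$, divide by
$n^2$ and let $n\to\infty$. By stationarity, for almost every $\delta$,
the two infinite-volume measures almost surely give the same mean to $N$
in each cell. As they are stochastically ordered,
\begin{equation}\label{eq:unique}
  \phi^0_{\theta+\delta}=\phi^1_{\theta+\delta}\quad
  \PP\text{-almost surely, for almost every }\delta.
\end{equation}

\paragraph{Reduction to a Lipschitz law.}
We shall prove that for every $\delta>0$ and almost every $\theta$, the
following hold under $\phi^0_{\theta+\delta}$.
\begin{itemize}
\item[(I)] Almost surely, some cluster contains circuits surrounding
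every bounded set.
\item[(II)] For large $|x|$, a dual path joins $(\frac12,0)$ to
$(x+\frac12,0)$ with probability at most $\e^{-c|x|}$, where $c>0$ does
not depend on $\theta$.
\end{itemize}
Both properties persist when the parameters increase. By
\eqref{eq:unique}, it is enough to prove them for
$\phi^1_{\theta+\delta}$, for all $\delta\in(0,1)$.

Write $\log\lambda_j$ as a non-decreasing function $\Phi$ of a uniform
variable. Since the support of $\mu$ is a compact interval, $\Phi$ is
continuous on $[0,1]$. Replacing $\Phi$ by a non-decreasing Lipschitz
function within distance $\delta/2$ gives an environment $\theta'$ of the
same type, with $\theta+\delta\geq\theta'+\delta/2$. We may thus assume,
while proving (I) and (II), that
\begin{equation}\label{eq:lipschitz}
  \theta_j\text{ is a non-decreasing Lipschitz function of }U_j,
\end{equation}
where the $U_j$ are independent and uniform on $[0,1]$. (For even $j$,
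replace the uniform variable $U$ by $1-U$.)

\section{Crossings of rectangles at the self-dual point}
\label{sec:crossings}

Let $H(n,T)$ be the event that a path in $[1,n]\times[0,T]$ joins the
left and right sides of this rectangle. Let $V(n,T)$ be the event that
such a path joins the bottom and the top. Non-integer widths are rounded
down. The first lemma identifies rectangles that can replace squares.

\begin{lemma}\label{lem:balanced}
There is a non-decreasing function $T(n)$, defined for $2\leq n\leq K/2$
and possibly depending on $K$, such that $c\log n\leq T(n)\leq\e^{Cn}$
and
\[
  \An_0\big(V(n,T(n))\big)=\tfrac12,\qquad
  \An_0\big(H(n,T(n))\big)\geq\tfrac12 .
\]
\end{lemma}

\begin{proof}
The probability of $V(n,T)$ is continuous and non-increasing in $T$, and
non-decreasing in $n$. A line without cuts provides a crossing, and the
cuts are dominated by a Poisson process of bounded intensity. A row of
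cells satisfying $G_b^-$ prevents a crossing. Hence
\[
  1-(1-\e^{-CT})^n\leq\An_0(V(n,T))\leq(1-c^n)^{\lfloor T\rfloor}.
\]
Let $T(n)$ be the largest $T$ for which the probability equals $\frac12$.
The complement of $V(n,T)$ is a dual horizontal crossing of
$[\frac12,n+\frac12]\times[0,T]$. By self-duality,
$\An_0(H(n+1,T(n)))=\frac12$.
\end{proof}

The next observation gives a little room in the vertical direction.

\begin{lemma}\label{lem:dilation}
For every $\theta$ and every $\ep>0$,
\[
  \phi^K_{\theta+\ep}\big(V(n,\e^{\ep}T)\big)\geq
  \phi^K_\theta\big(V(n,T)\big),\qquad
  \phi^K_{\theta+\ep}\big(H(n,\e^{-\ep}T)\big)\geq
  \phi^K_\theta\big(H(n,T)\big).
\]
\end{lemma}

\begin{proof}
The dilation $t\mapsto\e^{\pm\ep}t$ multiplies all intensities by
$\e^{\mp\ep}$ and preserves the number of clusters. It maps
$\phi^K_\theta$ to a measure $\phi^K_{\theta'}$ with
$|\theta'_j-\theta_j|=\ep$ for all $j$, and this measure is dominated by
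$\phi^K_{\theta+\ep}$.
\end{proof}

We shall combine crossings in the usual way. Two vertical crossings of
overlapping rectangles are joined by a horizontal crossing of the
overlap, and similarly with the directions exchanged. Thus, for every
integer $M\geq1$:
\begin{itemize}
\item[(G1)] If $T_1<T_2$, then $V(n,M(T_2-T_1))$ contains an intersection
of $M$ translates of $V(n,T_2)$ and $M$ translates of $H(n,T_1)$, all
translations being vertical.
\item[(G2)] If $n_1<n_2$, then $H(M(n_2-n_1),T)$ contains an intersection
of $M$ translates of $H(n_2,T)$ and $M$ translates of $V(n_1,T)$, all
translations being horizontal.
\end{itemize}

\section{Sharp thresholds for crossings and minimal cuts}
\label{sec:threshold}

In this section rectangles have integer corners. Each possible position
of a cut or bridge lies in three of the regions $R_b^\pm$. Therefore
$N-\frac13\sum_b(\one_{G_b^+}-\one_{G_b^-})$ is increasing, for any
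finite set of cells in the sum. Together with \eqref{eq:russo}, the FKG
inequality and finite energy, this gives, for increasing $f$,
\begin{equation}\label{eq:cells}
  \frac{d}{d\delta}\phi_{\theta+\delta}[f]\geq
  c_0\sum_b\Big(\phi_{\theta+\delta}[f\,|\,G_b^+]
  -\phi_{\theta+\delta}[f\,|\,G_b^-]\Big).
\end{equation}
All terms are non-negative. In a box, the sum is over interior cells.

Let $X(n,T)$ be the least number of cells that must be closed to destroy
$V(n,T)$. Define $Y(n,T)$ in the same way from $H(n,T)$. These variables
are increasing, and $X(n,T)\leq n$. Adding a bridge or removing a cut
raises them by at most $1$, since closing one cell cancels the change.
Moreover, $X$ is superadditive over rectangles placed side by side, and
$Y$ is superadditive over rectangles placed one above another.

The first inequality below is that of Grimmett and Piza~\cite{GP}, which
is also used in~\cite{BDC}. The second is a continuous-time form of the
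sprinkling lemma of~\cite{ACCFR}.

\begin{proposition}\label{prop:hamming}
Let $\ep\in(0,1)$, and let $W$ be a bounded local increasing function
such that $N-W$ is increasing. For every $r$,
\begin{equation}\label{eq:hamming}
  \phi^1_{\theta+\ep}(W\leq r)\leq
  \exp\big(-\ep(\phi^1_\theta[W]-r)\big).
\end{equation}
Furthermore, there exists $c(\ep)>0$ such that, for $X=X(n,T)$,
\begin{equation}\label{eq:sprinkle}
  \phi^1_{\theta+\ep}[X]\geq c(\ep)\log\frac1{\phi^1_\theta(X=0)} .
\end{equation}
\end{proposition}

\begin{proof}
We work in a large wired box and pass to the limit at the end. The event
$D=\{W\leq r\}$ is decreasing, so the FKG inequality gives
\[
  \frac{d}{d\delta}\phi_{\theta+\delta}(D)=\Cov(N,\one_D)
  \leq\Cov(W,\one_D)\leq
  \phi_{\theta+\delta}(D)\big(r-\phi_{\theta+\delta}[W]\big).
\]
Since $\phi_{\theta+\delta}[W]\geq\phi_\theta[W]$, integration proves
\eqref{eq:hamming}.

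For \eqref{eq:sprinkle}, let $g(\delta,z)=\phi_{\theta+\delta}[z^X]$,
where $0\leq z<1$. The function $z^{X(\omega^b)}$ is decreasing and
equals $z^X$ on $G_b^-$. By the FKG inequality,
\[
  \phi[z^X\,|\,G_b^-]\geq\phi[z^{X(\omega^b)}],\qquad
  \phi[z^X\,|\,G_b^+]\leq\phi[z^X].
\]
We always have $X(\omega^b)\leq X(\omega)$, with strict inequality for
the $X(\omega)$ cells of an optimal set. Hence \eqref{eq:cells}, applied
to $-z^X$, yields
\[
  -\partial_\delta g\geq c_0(1-z)\,\phi_{\theta+\delta}[Xz^{X-1}]
  =c_0(1-z)\,\partial_zg .
\]
It follows that $g(\delta,1-\e^{-c_0\delta})$ is non-increasing. With
$z=1-\e^{-c_0\ep}$, we get
$\phi_{\theta+\ep}[z^X]\leq\phi_\theta(X=0)$, and Jensen's inequality
concludes the proof.
\end{proof}

As a consequence, making a rectangle taller has only a logarithmic cost.

\begin{proposition}\label{prop:extend}
Let $m=\min\{\phi^1_\theta[X(n,2\tau)],\,\phi^1_\theta[Y(n,\tau)]\}$. For
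every integer $M\geq2$ and every $\ep\in(0,1)$,
\[
  \phi^1_{\theta+\ep}[X(n,M\tau)]\geq m-\frac{1+\log(2M)}{\ep}.
\]
\end{proposition}

\begin{proof}
Apply (G1) to the configuration obtained after closing cells. It shows
that $X(n,M\tau)$ is at least the minimum of $2M$ vertical translates of
$X(n,2\tau)$ and $Y(n,\tau)$. By \eqref{eq:hamming},
\[
  \phi^1_{\theta+\ep}\big(X(n,M\tau)\leq m-v\big)
  \leq\min\{1,2M\e^{-\ep v}\}.
\]
Integrate over $v>0$.
\end{proof}

\bigskip

We turn to influences. For an event in a product space, the
\emph{influence} of a coordinate is the probability that the other
coordinates do not determine whether the event occurs.

\begin{theorem}[see \cite{BKKKL} and {\cite[Theorem 3.4]{FK}}]
\label{thm:bkkkl}
There is an absolute constant $c>0$ with the following property. If an
event in a finite product of standard probability spaces has probability
$g$, and all its influences are at most $\iota$, then their sum is at
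least $c\,g(1-g)\log(1/\iota)$.
\end{theorem}

In~\cite{BDC} an inequality of this type is applied to
translation-invariant events. We need it for events that are only nearly
invariant, and we also need to include the environment among the
variables.

\begin{proposition}\label{prop:influence}
Let $A$ be $H(n,T)$ or $V(n,T)$. Consider either of the following
settings.
\begin{itemize}
\item[(a)] The environment is fixed, $g(\delta)=\phi^K_{\theta+\delta}(A)$
and $\alpha(\delta)=\phi^K_{\theta+\delta}(A\triangle A')$, where $A'$ is
the translate of $A$ by one unit in time.
\item[(b)] We have $g(\delta)=\An_\delta(A)$ and
$\alpha(\delta)=\An_\delta(A\triangle A')+1/K$, where $A'$ is the
translate of $A$ by one unit in space.
\end{itemize}
Then $g'\geq c\,g(1-g)\log(c/\alpha)$.
\end{proposition}

\begin{proof}
We treat (b). For (a), omit the variables $U_j$ and the expectations
$\E$. Write $\phi=\phi^K_{\theta+\delta}$ and $f(U)=\phi(A)$, where $U$
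is as in \eqref{eq:lipschitz}. Let $U^{j,k}$ be obtained from $U$ by
flipping the $k$th binary digit of $U_j$. Set
\[
  u_b=\E\big[\phi(A\,|\,G_b^+)-\phi(A\,|\,G_b^-)\big],\qquad
  w_{j,k}=\E\big|f(U)-f(U^{j,k})\big|.
\]
Let $\Sigma$ be the sum of all these numbers and $\iota$ their supremum.

\paragraph{Step 1: $\Sigma\leq Cg'$.}
For the $u_b$, this is \eqref{eq:cells}. Fix all coordinates but $U_j$,
and let $\psi$ be the resulting non-decreasing function of $U_j$. The
mean change of $\psi$ under a flip of the $k$th digit is at most
\[
  2\int_0^{1-2^{-k}}\big(\psi(v+2^{-k})-\psi(v)\big)\,dv
  \leq2^{1-k}\int_0^1\psi'(v)\,dv .
\]
By \eqref{eq:lipschitz}, this gives
$w_{j,k}\leq C2^{-k}\E[\partial_{\theta_j}\phi(A)]$. Sum over $j$ and
$k$.

\paragraph{Step 2: $\Sigma\geq c\,g(1-g)\log(1/\iota)$.}
First consider the lattice approximation on a cylinder of finite height.
Order the cells that meet the rectangle. Sample their edges one at a
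time, cell after cell, declaring an edge open when an independent uniform
variable falls below its conditional probability of being open. These
conditional probabilities increase with $\theta$ and with the states
already sampled. This is the representation used in~\cite{GG}.

We regard $A$ as an event in the following independent coordinates: the
vector of uniform variables of each cell, the first $k_0$ digits of each
$U_j$, and the remaining digits of each $U_j$ taken together. The sample
is monotone in $U_j$. Thus the influence of a single digit is $w_{j,k}$.
The influence of the remaining digits is at most $2^{-k_0}$, as one sees
by telescoping over the dyadic intervals.

Now fix a cell $b$, and let $\xi$ be the configuration in the earlier
cells. Whatever the variables of $b$ are, the sample lies between those
obtained by forcing all edges of $b$ to be closed and by forcing them to
be open. The influence of $b$ is therefore at most the mean of
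\[
  \phi(A\,|\,\xi,\text{ all edges of $b$ open})
  -\phi(A\,|\,\xi,\text{ all edges of $b$ closed}).
\]
The first term increases if we declare all edges of $R_b^+$ open,
including those already fixed by $\xi$. It is then an increasing function
of the part of $\xi$ outside $R_b^+$. By the FKG inequality, its
$\phi$-mean is at most
\[
  \phi(A\,|\,\text{all edges of $R_b^+$ open})=\phi(A\,|\,G_b^+).
\]
In the same way, the $\phi$-mean of the second term is at least
$\phi(A\,|\,G_b^-)$. So the influence of $b$ is at most $u_b$.

Theorem~\ref{thm:bkkkl} now gives an inequality between finitely many of
these quantities. They all converge when the mesh tends to $0$ and then
the height tends to infinity. Finally, let $k_0\to\infty$.

\paragraph{Step 3: $\iota^2\leq C\alpha\Sigma$.}
Replacing $A$ by $A'$ changes each $w_{j,k}$ by at most $2\alpha$. By
finite energy, it changes each $u_b$ by at most $C_1\alpha$, for some
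$C_1\geq2$. By translation invariance, this replacement just shifts the
indices. If one term equals $v$, then its first
$\lceil v/(2C_1\alpha)\rceil$ translates, starting with itself, are all
at least $v/2$. Their indices are distinct. In case (b) this holds
because $\alpha\geq1/K$. Hence $\Sigma\geq v^2/(4C_1\alpha)$.

\paragraph{Conclusion.}
If $\Sigma\geq\alpha^{-1/2}$, then $\Sigma\geq\log(1/\alpha)$. Otherwise
$\iota\leq C\alpha^{1/4}$ by Step~3, and Step~2 applies. In both cases
Step~1 finishes the proof.
\end{proof}

\begin{theorem}\label{thm:threshold}
Let $\ep\in(0,1)$. There exist $c,C>0$ such that the following hold for
$\delta\in[0,1]$ and all integers $T\geq2$, $4\leq n\leq K/2$ and
$1\leq s\leq n/2$.
\begin{itemize}
\item[(i)] Let $A$ be $H(n,T)$ or $V(n,T)$. If
$\phi^K_{\theta+\delta}(A)\geq\frac1{18}$, then
$\phi^K_{\theta+\delta+\ep}(A)\geq1-CT^{-c}$.
\item[(ii)] If $\An_\delta(V(n,T))\geq\frac1{18}$, then
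$\An_{\delta+\ep}(V(n+s,T))\geq1-Cs^{-c}$. If
$\An_\delta(H(n,T))\geq\frac1{18}$, then
$\An_{\delta+\ep}(H(n-s,T))\geq1-Cs^{-c}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\bar\alpha$ be the average of $\alpha$ over $[\delta,\delta+\ep]$.
By Proposition~\ref{prop:influence} and Jensen's inequality,
$\log\frac{g}{1-g}$ increases by at least $c\ep\log(c/\bar\alpha)$ on
this interval. It remains to bound $\bar\alpha$.

In (i), if $A=V(n,T)$, then both $A$ and $A'$ contain $V(n,T+1)$.
Lemma~\ref{lem:dilation} gives $\alpha(v)\leq2(g(v)-g(v-1/T))$. If
$A=H(n,T)$, then both events are contained in $H(n,T+1)$, and
$\alpha(v)\leq2(g(v+1/T)-g(v))$. In either case
$\bar\alpha\leq2/(\ep T)$.

In (ii), for $A=V(m,T)$ we have
\[
  \alpha(v)\leq2\big(\An_v(V(m+1,T))-\An_v(V(m,T))\big)+1/K.
\]
Summing over $n\leq m<n+s$, we find an $m$ with $\bar\alpha\leq3/s$.
Since $V(n,T)\subset V(m,T)\subset V(n+s,T)$, the claim follows. For
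horizontal crossings, use $n-s\leq m<n$ and the fact that $H(m,T)$ and
its translate both contain $H(m+1,T)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:critical} and~\ref{thm:decay}}
\label{sec:proofs}

We first show that above the self-dual point the rectangles of
Lemma~\ref{lem:balanced} can be made much taller, and then that they can
also be made wider. These estimates yield large minimal cuts, which
suffice for Theorem~\ref{thm:critical}. For Theorem~\ref{thm:decay} we
improve the bound on minimal cuts to a linear one. Constants may now
depend on the distance to the self-dual point.

\begin{lemma}\label{lem:taller}
For $\ep\in(0,\frac14)$ there exists $\eta\in(0,1)$ such that, for all
large $n$ and all $K\geq2n$,
\[
  \An_{2\ep}\big(V(n,T(n)^{1+\eta})\big)\geq\tfrac1{18}.
\]
\end{lemma}

\begin{proof}
Write $T=T(n)$, and recall that $T\geq c\log n$. By
Lemma~\ref{lem:balanced}, each of the inequalities
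$\phi^K_\theta(V(n,T))\geq\frac14$ and $\phi^K_\theta(H(n,T))\geq\frac14$
has $\PP$-probability at least $\frac13$. By the Harris inequality, both
hold with probability at least $\frac19$. Fix such a $\theta$.

Let $T_1=\lceil T\rceil$ and $T_2=\lfloor\e^\ep T\rfloor$, so that
$T_2-T_1\geq\ep T/2$ for large $n$. By Lemma~\ref{lem:dilation}, the
events $H(n,T_1)$ and $V(n,T_2)$ have probability at least $\frac14$ at
$\theta+\ep$. By Theorem~\ref{thm:threshold}(i), they have probability at
least $1-CT^{-c}$ at $\theta+2\ep$, and we may assume $c\leq1$. Apply
(G1) with $M=\lceil T^{c/2}\rceil$ and a union bound. For large $n$ we
obtain $\phi^K_{\theta+2\ep}(V(n,T^{1+c/4}))\geq\frac12$.
\end{proof}

From now on we abbreviate $\phi_\delta=\phi^1_{\theta+\delta}$. The next
proposition replaces the Russo--Seymour--Welsh estimate of~\cite{BDC}.

\begin{proposition}\label{prop:rsw}
Let $\delta\in(0,1)$. There exist $a\in(0,\frac12)$ and positive integers
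$t_L$, with $t_L\leq t_{L'}$ whenever $L'\geq2L$, such that the following
holds for all large $L$. Set $v_L=2\lceil L^at_L^{1+a}\rceil$. With
$\PP$-probability at least $1-L^{-a}$,
\begin{equation}\label{eq:rsw}
  \phi_\delta\big(H(L^{1+a},t_L)\big)\geq\tfrac12
  \qquad\text{and}\qquad
  \phi_\delta\big(V(L,v_L)\big)\geq1-v_L^{-a}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\ep=\delta/4$, and let $\eta$ be given by Lemma~\ref{lem:taller}. We
begin on a cylinder with $K\geq L^2$.

\paragraph{Choice of a width.}
Let $s=\lfloor L/\log^2L\rfloor$ and $n_i=\lceil L/4\rceil+3is$ for
$0\leq i\leq(\log^2L)/20$. All $n_i$ lie in $[L/4,L/2]$, and
$1\leq\log T(n_i)\leq CL$. The logarithm cannot be multiplied by
$1+\eta/2$ at each of these steps. Hence some $n=n_i$, other than the
last, satisfies
\[
  T(n+3s)\leq T(n)^{1+\eta/2}.
\]
Set $t=\lceil T(n+3s)\rceil$ and $t'=\lfloor T(n)^{1+\eta}\rfloor$. For
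large $L$ we have $t'\geq2t^{1+\eta/4}$.

\paragraph{Long crossings.}
Apply Theorem~\ref{thm:threshold}(ii) to $V(n,t')$, using
Lemma~\ref{lem:taller}, and to $H(n+3s,t)$, using
Lemma~\ref{lem:balanced}. For some $a_0\in(0,\eta/4]$ we get
\[
  \An_{3\ep}\big(V(n+s,t')\big)\geq1-L^{-3a_0},\qquad
  \An_{3\ep}\big(H(n+2s,t)\big)\geq1-L^{-3a_0}.
\]
The first rectangle is both narrower and taller than the second, so both
gluing rules apply. Use (G2) at height $t$ with
$M=\lceil L^{1+a_0}/s\rceil$, and (G1) at width $n+s$ with
$M=\lceil L^{a_0}\rceil$. With $v=\lfloor L^{a_0}t^{1+a_0}\rfloor$, union
bounds give
\[
  \An_{3\ep}\big(H(L^{1+a_0},t)\big)\geq1-L^{-a_0},\qquad
  \An_{3\ep}\big(V(L,v)\big)\geq1-L^{-a_0}.
\]
By Markov's inequality, with $\PP$-probability at least $1-4L^{-a_0}$,
both events have $\phi^K_{\theta+3\ep}$-probability at least $\frac12$.
Theorem~\ref{thm:threshold}(i) then gives
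$\phi^K_{\theta+\delta}(V(L,v))\geq1-Cv^{-c}$. For a sufficiently small
$a<a_0$, this proves \eqref{eq:rsw} on the cylinder with $t_L=t$. The
monotonicity of $t_L$ follows from that of $T$, since
$L/4\leq n+3s\leq L/2$.

\paragraph{Passage to the plane.}
The integer $t_L$ depends on $K$, but it is at most $\e^{CL}+1$. By a
diagonal extraction, there is a sequence $K\to\infty$ along which every
$t_L$ is eventually constant. For a fixed box $\Lambda$ and large $K$,
the restriction of $\phi^K_{\theta+\delta}$ to $\Lambda$ is dominated by
$\phi^1_{\theta+\delta,\Lambda}$. The estimate therefore holds in every
sufficiently large wired box. Let $\Lambda$ increase to $\Z\times\R$.
\end{proof}

\begin{proposition}\label{prop:cuts}
Let $\delta\in(0,1)$. There exist $\beta\in(0,1)$ and integers
$\tau_L\geq L$, with $\tau_L\leq\tau_{L'}$ whenever $L'\geq4L$, such that
for all large $L$, with $\PP$-probability at least $1-L^{-\beta}$,
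\[
  \phi_\delta\big[Y(L^{1+\beta},\tau_L)\big]\geq L^2
  \qquad\text{and}\qquad
  \phi_\delta\big[X(L,4\tau_L)\big]\geq L^\beta\log\tau_L .
\]
\end{proposition}

\begin{proof}
Let $\ep=\delta/3$. Apply Proposition~\ref{prop:rsw} with parameter $\ep$
at the scale $\ell=\lfloor L^{1-a/2}\rfloor$. Write $t=t_\ell$ and
$v=v_\ell$, and set $\beta=a/8$ and $\tau_L=2L^2t$. Note that
$\ell^{1+a}\geq L^{1+\beta}$ and that $\tau_L$ has the stated
monotonicity.

The interval $[1,L]$ contains $\lfloor L/\ell\rfloor\geq L^{a/2}-1$
disjoint translates of $[1,\ell]$. With $\PP$-probability at least
$1-3\ell^{-a}\geq1-L^{-\beta}$, the first estimate in \eqref{eq:rsw}
holds at scale $\ell$, and the second holds for at least half of these
translates. Here we used Markov's inequality for the number of failures.
Fix such an environment.

Superadditivity of $Y$ gives $\phi_\ep[Y(L^{1+\beta},kt)]\geq k/2$ for
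every integer $k\geq1$. This proves the first claim. It also gives
\[
  \phi_\ep[Y(L,v/2)]\geq\tfrac12\lfloor\ell^at^a\rfloor
  \geq cL^{a/2}\log v .
\]
By \eqref{eq:sprinkle} and superadditivity of $X$,
\[
  \phi_{2\ep}[X(L,v)]\geq cL^{a/2}\log v .
\]
Now use Proposition~\ref{prop:extend} with $\tau=v/2$ and $M=4\tau_L$.
Since $X$ decreases with the height,
\[
  \phi_{3\ep}[X(L,4\tau_L)]\geq cL^{a/2}\log v-C\log\tau_L .
\]
As $v\geq\ell^at$, we have $\log\tau_L\leq C\log v$, and the second claim
follows.
\end{proof}

Fix $\delta\in(0,1)$ and put $\ep=\delta/4$. Let $\beta$ and $\tau_L$ be
given by Proposition~\ref{prop:cuts} with parameter $\ep$. For a large
integer $L_0$, define
\[
  L_{k+1}=L_k\lfloor L_k^{\beta/2}\rfloor,\qquad T_k=\tau_{L_k}.
\]
We choose $L_0$ so large that the proposition applies to every $L_k$ and
\begin{equation}\label{eq:scales}
  4L_k\leq L_{k+1}\leq\tfrac15L_k^{1+\beta},\qquad
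  \sum_{k\geq0}L_k^{-\beta/2}\leq\frac{\ep}{10}.
\end{equation}
In particular, $T_k$ is non-decreasing and tends to infinity.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
At level $k$, consider vertical crossings of the two rectangles
\[
  \big(\pm[L_k+1,2L_k]\big)\times[-2T_k,2T_k]
\]
and horizontal crossings of the two rectangles
\[
  [-2L_{k+1},2L_{k+1}]\times\big(\pm[T_k,2T_k]\big).
\]
By Proposition~\ref{prop:cuts} and the Borel--Cantelli lemma, for almost
every $\theta$ and all large $k$, the four corresponding minimal cuts
have $\phi_\ep$-mean at least $L_k^\beta$. By \eqref{eq:hamming}, each
crossing is then absent with $\phi_\delta$-probability at most
$\exp(-\ep L_k^\beta)$. So $\phi_\delta$-almost surely, all four are
present for every large $k$.

The crossings of level $k$ contain a circuit surrounding
$(-L_k,L_k)\times(-T_k,T_k)$. The horizontal ones also meet the vertical
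crossings of level $k+1$. This proves (I).

We return to a general $\mu$, for which (I) now holds as well. For
$\delta>0$, it gives an unbounded cluster under $\phi^0_{\theta+\delta}$
and excludes an unbounded dual cluster. Conditioning on the outermost
circuit in a large box shows that $\phi^0_{\theta+\delta}$ dominates
$\phi^1_{\theta+\delta}$, so the two are equal. The statements for
$\delta<0$ follow by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
By duality, it suffices to prove (II). We keep the notation introduced
before the previous proof.

\paragraph{Step 1: minimal cuts grow linearly.}
Let $\delta_1=\ep$ and $\delta_{k+1}=\delta_k+L_k^{-\beta/2}$, so that
$\delta_k\leq2\ep$. For $k\geq1$ set
\[
  F_k=\E\,\phi_{\delta_k}\big[X(L_k,2T_{k-1})\big].
\]
Since $T_{k-1}\leq T_k$, Proposition~\ref{prop:cuts} gives
\begin{equation}\label{eq:apriori}
  F_k\geq\tfrac12L_k^\beta\log T_k .
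\end{equation}
Let $\mathcal G_k$ be the set of environments for which
$\phi_\ep[Y(L_k,T_{k-1})]\geq L_k$. It is increasing, and its probability
is at least $1-L_{k-1}^{-\beta}$ by the same proposition and
\eqref{eq:scales}.

Apply Proposition~\ref{prop:extend} between $\delta_k$ and
$\delta_{k+1}$, with $n=L_k$, $\tau=T_{k-1}$ and $M=2T_k$. On
$\mathcal G_k$ the minimum defining $m$ is attained by $X$, because
$X\leq L_k$. Hence
\[
  \phi_{\delta_{k+1}}[X(L_k,2T_k)]\geq
  \one_{\mathcal G_k}\,\phi_{\delta_k}[X(L_k,2T_{k-1})]
  -2L_k^{\beta/2}\log T_k .
\]
By the Harris inequality, the first term on the right has mean at least
$(1-L_{k-1}^{-\beta})F_k$. By \eqref{eq:apriori}, the subtracted term is
at most $4L_k^{-\beta/2}F_k$. Splitting $[1,L_{k+1}]$ into intervals of
length $L_k$, we obtain
\[
  \frac{F_{k+1}}{L_{k+1}}\geq
  \big(1-L_{k-1}^{-\beta}-4L_k^{-\beta/2}\big)\frac{F_k}{L_k}.
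\]
By \eqref{eq:scales}, the product of these factors is positive. So there
exists $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:linear}
  \E\,\phi_{2\ep}\big[X(L_k,2T_{k-1})\big]\geq\gamma L_k
  \qquad\text{for all }k\geq1.
\end{equation}

\paragraph{Step 2: the cost of a dual connection.}
Let $D(x,y)$ be the least number of cells that must be closed for a dual
path to join $(x+\frac12,0)$ to $(y+\frac12,0)$. It satisfies the
triangle inequality, and $D(x,y)\leq|x-y|$.

Write $L=L_k$ and $T=T_{k-1}$. Consider vertical crossings of
$[1-L,0]\times[-T,T]$ and $[1,L]\times[-T,T]$, and horizontal crossings
of $[1-L,L]\times[0,T]$ and $[1-L,L]\times[-T,0]$. Together they separate
$(\frac12,0)$ from $(L+\frac12,0)$. Thus $D(0,L)$ is at least the
smallest of the four corresponding minimal cuts.

By \eqref{eq:linear} and the bound $X\leq L$, each of the first two cuts
has $\phi_{2\ep}$-mean at least $\gamma L/2$ with $\PP$-probability at
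least $\gamma/2$. For the last two, Proposition~\ref{prop:cuts} gives the
same lower bound with probability tending to $1$. By the Harris
inequality, all four bounds hold with probability at least $\gamma^2/8$
when $k$ is large. In that case, \eqref{eq:hamming} shows that
$D(0,L)\geq\gamma L/4$ with $\phi_{3\ep}$-probability at least $\frac12$.
Therefore
\begin{equation}\label{eq:distance}
  \E\,\phi_{3\ep}[D(0,L_k)]\geq\gamma^3L_k/64
  \qquad\text{for all large }k.
\end{equation}

\paragraph{Step 3: exponential decay.}
The family $\phi_{3\ep}[D(x,y)]$ is subadditive, and it is stationary and
ergodic under shifts of the environment. By Kingman's
theorem~\cite{Kingman}, $\phi_{3\ep}[D(0,x)]/|x|$ converges almost surely
and in mean to a constant $\kappa$ as $|x|\to\infty$. By
\eqref{eq:distance}, we have $\kappa>0$.

Let $D_R\geq D(0,x)$ be the same cost with dual paths restricted to
$[-R,R]^2$, where $R>|x|+1$. Inequality \eqref{eq:hamming} applies to
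$D_R$. Letting $R\to\infty$, we get
\[
  \phi_\delta\big(D(0,x)=0\big)\leq
  \exp\big(-\ep\,\phi_{3\ep}[D(0,x)]\big)\leq\e^{-\ep\kappa|x|/2}
\]
for almost every $\theta$ and all large $|x|$. This is (II).
\end{proof}

\section{The Potts and Heisenberg chains}\label{sec:chains}

Both applications rest on the graphical representations
of~\cite{AKN,AN}. Let $\phi^{(n)}$ be the measure with parameter
$\theta+\delta$ on the strip $[-n,n]\times\R$, with free boundary
conditions. It increases to $\phi^0_{\theta+\delta}$, which is the
measure $\phi$ of Theorem~\ref{thm:critical}.

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
In the Poisson expansion of the semigroup, the interaction produces
bridges at rate $J_x$ and the operator $M_x$ produces cuts at rate $h_x$.
Each cluster carries an independent uniform spin. Consequently,
\[
  \Gamma(x)=(1-1/q)\,\phi\big((0,0)\leftrightarrow(x,0)\big).
\]
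For $\delta<0$, apply Theorem~\ref{thm:decay}. For $\delta>0$, let
$\rho(x)$ be the $\phi$-probability that the cluster of $(x,0)$ is
unbounded. By (I), the unbounded cluster exists and is unique. By finite
energy, $\rho(0)>0$ almost surely. The FKG and Harris inequalities give
\[
  \E\,\Gamma(x)\geq(1-1/q)\,\E[\rho(0)\rho(x)]
  \geq(1-1/q)\,\big(\E\rho(0)\big)^2>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heisenberg}]
Let $\kappa_j=\lambda_j\e^{(-1)^{j+1}\delta}$. Aizenman and
Nachtergaele~\cite{AN} represent the ground state by loops. These are
built from Poisson processes of intensity $\kappa_j/2$ on the bonds, with
weight $2^{\#\text{loops}}$. The quantity
$|\langle\mathbf S_0\cdot\mathbf S_j\rangle_n|$ is $3/4$ times the
probability that the spins $0$ and $j$ lie on the same loop at time $0$.

Place the bond $j$ at the abscissa $j/2$. Read the points on even bonds
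as cuts and those on odd bonds as bridges. The loops are then the
interfaces between clusters and dual clusters, and Euler's formula shows
that $2^{\#\text{loops}}$ is proportional to
$4^{\#\text{clusters}}\,2^N$. We obtain the random-cluster model with
$q=4$, cut intensities $\kappa_{2x}/4$ and bridge intensities
$\kappa_{2x+1}$. Up to a dilation of time, this is $\phi^{(n)}$.

If two spins lie on the same loop, then the primal points next to them
are connected, and so are the dual points next to them. For $\delta<0$,
we use the primal connection and Theorem~\ref{thm:decay}. For $\delta>0$,
we use the dual connection and (II). Connections that leave every fixed
box do not contribute as $n\to\infty$, because dual clusters are bounded
by (I).
\end{proof}

\end{document}
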